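\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage{parskip}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\newtheorem{construction}[thm]{Construction}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\G}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bs}{\backslash}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\cdim}{Confdim}

\title{Hyperbolic groups with a common model geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

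\begin{document}

\begin{abstract}
We prove that a hyperbolic group with a finite hierarchy over virtually cyclic subgroups is commensurable to every group with which it shares a model geometry. This applies to surface amalgams, to hyperbolic limit groups, and to all torsion-free hyperbolic groups of conformal dimension at most one. Leighton's covering theorem holds for all finite complexes with such a fundamental group. Both results fail for cubulated hyperbolic groups in general. We construct infinitely many compact special square complexes with the same universal cover whose fundamental groups are hyperbolic, have Menger curve boundary, and are pairwise incommensurable. This answers Haglund's question on common covers of special cube complexes in the negative.
\end{abstract}

\maketitle

\section{Introduction}

An isometric action is \emph{geometric} if it is proper and cocompact, and a proper geodesic space with a geometric action of $\G$ is a \emph{model geometry} for $\G$. Groups that share a model geometry are quasi-isometric. We call $\G$ \emph{action rigid} if every group that shares a model geometry with $\G$ is abstractly commensurable to $\G$.

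Free groups and closed surface groups are action rigid. Uniform lattices in $\Hy^n$ for $n\geq 3$ are not, and neither are products of two non-abelian free groups \cite{BM00}. Stark--Woodhouse \cite{SW19} studied \emph{simple surface amalgams}, formed by gluing $k\geq3$ surfaces with connected boundary along their boundaries. They proved that two fundamental groups of such spaces are commensurable if they share a model geometry. They asked whether the same holds for one-ended hyperbolic groups whose JSJ decomposition has only two-ended and hanging Fuchsian vertex groups.

Later work has treated other splittings. Shepherd--Woodhouse \cite{ShW22} proved quasi-isometric rigidity, and hence action rigidity, for one-ended hyperbolic groups whose JSJ vertex groups are virtually free and none of which is hanging. Taam--Touikan \cite{TT} did so when the rigid vertex groups are closed surface groups. Margolis--Shepherd--Stark--Woodhouse \cite{MSSW}, extending \cite{SW24}, proved action rigidity for many graphs of groups whose vertex groups are \emph{graphically discrete}, a condition that non-abelian free groups do not satisfy.

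Our first theorem allows arbitrary cyclic splittings, iterated any number of times. Say that the trivial group has \emph{height} $0$, and that a group has height at most $n+1$ if it acts on a tree with cyclic (possibly trivial) edge stabilizers and with vertex stabilizers of height at most $n$. Let $\cH$ be the class of hyperbolic groups that have a finite-index subgroup of finite height.

\begin{thm}\label{thm:main}
Let $\G\in\cH$ and let $\G'$ be any group. The following are equivalent.
\begin{enumerate}
\item Some finite-index subgroups of $\G$ and $\G'$ share a model geometry.
\item The groups $\G$ and $\G'$ are abstractly commensurable.
\end{enumerate}
In particular, every group in $\cH$ is action rigid.
\end{thm}

By Theorem~\ref{thm:wise} below, $\cH$ contains every hyperbolic group with a finite hierarchy over virtually cyclic subgroups ending in finite groups. So it contains all hyperbolic graphs of virtually free groups with two-ended edge groups, including those in the question of Stark--Woodhouse. It also contains all hyperbolic limit groups \cite{Sel01}. By Carrasco--Mackay \cite{CM22}, a torsion-free hyperbolic group lies in $\cH$ exactly when its boundary has conformal dimension at most one. The finite-index subgroups in Condition~(1) are needed, since commensurable virtually free groups need not share a model geometry \cite{MSW03}.

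Leighton \cite{Lei82} proved that two finite graphs with the same universal cover have a common finite cover; see also \cite{BK90}. His theorem has been extended to graphs with fins \cite{Woo21}, to complexes with free fundamental group \cite{BS22}, and to certain buildings and cube complexes \cite{Hag06,Hua18,She24}. We obtain the following extension.

\begin{thm}\label{thm:leighton}
Let $K$ and $K'$ be finite simplicial complexes, or compact non-positively curved cube complexes, with isomorphic universal covers. If $\pi_1K\in\cH$, then $K$ and $K'$ have isomorphic finite covers.
\end{thm}

One would like to replace $\cH$ by a much larger class. Haglund \cite[Problem 2.4]{Hag06} asked whether Leighton's theorem holds for all compact special cube complexes, and this is stated as a conjecture in \cite{SW19}. The introduction of \cite{MSSW} asks whether symmetric spaces are the only source of failure of action rigidity among hyperbolic groups. It also records as open whether hyperbolic groups with Menger curve boundary are quasi-isometrically rigid. The answer to all three questions is no.

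\begin{thm}\label{thm:counter}
There are compact special square complexes $\widehat Z_1,\widehat Z_2,\dots$ with isomorphic universal covers such that the groups $\pi_1\widehat Z_n$ are hyperbolic, have Menger curve boundary, and are pairwise not abstractly commensurable. In particular, no two of these complexes have a common finite cover.
\end{thm}

\subsection{Method of Proof}

Theorems~\ref{thm:main} and \ref{thm:leighton} reduce to finding a finite $\G$-orbit in $G/\La$, where $\G$ and $\La$ are lattices in the automorphism group $G$ of a graph. We prove, by induction along the hierarchy, that some weighted union of finite orbits is exactly equidistributed at any prescribed scale. The finite sets obtained for the vertex groups can be glued together if the edge stabilizers in $G$ act discretely on the edge spaces, but in general they do not. The main step, Proposition~\ref{prop:periodic}, replaces $G$ by a subgroup that approximates $G$ at the given scale and does act discretely on the edge spaces. The use of equidistribution to solve gluing equations goes back to Agol \cite{Ago13}, and in this context to \cite{Woo21,She22,ShW22}.

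For Theorem~\ref{thm:counter}, the Rips construction \cite{Rip82,Wis98} gives a square complex $X$, a finite graph $Y\to X$, and a double cover of $Y$ that becomes trivial over the universal cover of $X$ but over no finite cover. We encode covers of $Y$ in square complexes in such a way that they can be recovered from the commensurability class of the fundamental group. To recover them we use $\ell_p$-cohomology to recognize vertex groups, as Bourdon--Kleiner do \cite{BK15}, and cut sets of Whitehead graphs to recognize a tree, as Cashen--Macura do \cite{CM11}.

\subsection{Generalizations}

Stark--Woodhouse also prove that their groups lie with finite index in a common overgroup. We make no such claim for $\cH$; common overlattices can fail to exist even for trees with fins \cite{She26}. The groups in Theorem~\ref{thm:counter} have large conformal dimension and contain finitely generated subgroups that are not quasi-convex. We do not know whether cubulated hyperbolic groups are action rigid if they have conformal dimension less than two, or if they are locally quasi-convex.

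\section{Preliminaries}

Actions on trees have no inversions, and the trivial group counts as cyclic. A graph with its path metric is identified with its vertex set when no confusion can arise. We use standard facts about quasi-convex sets and nearest-point projections in hyperbolic spaces without comment.

\subsection{Groups acting on graphs}

\begin{defn}
Let $X$ be a connected, locally finite, hyperbolic simplicial graph, and let $G\leq\Aut(X)$ be closed. By a \emph{lattice} in $G$ we always mean a torsion-free, discrete, cocompact subgroup acting cocompactly on $X$. The pair $(X,G)$ is a \emph{model} if $G$ contains a lattice. We write $G_{(P)}$ for the pointwise stabilizer of $P\subset X$.

A map $h:X\to X$ is \emph{$R$-locally in $G$} if it agrees with an element of $G$ on each ball of radius $R$. The model is \emph{local} if, for some $R$, every such map belongs to $G$.
\end{defn}

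This is a version of the $k$-closed groups of \cite{BEW15}. Note that if $\La$ is a lattice and $G_0\leq G$ is open, then $G/\La$ is a finite union of compact $G_0$-orbits. Part (2) of the next lemma is Kitchens' argument that group shifts have finite type \cite{Kit87}.

\begin{lemma}\label{lem:local}
A model $(X,G)$ is local in each of the following cases.
\begin{enumerate}
\item $G=\Aut(X)$.
\item $X$ is finite or two-ended.
\item $G$ is an open subgroup of $G'$, where $(X,G')$ is local.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For large $R$, a map that is $R$-locally in $\Aut(X)$ induces a self-covering of a simply connected Rips complex of $X$. So it is bijective, and hence an automorphism.

(2) The finite case is clear. Otherwise let $t$ generate a lattice, let $L_0$ be a set of representatives of the $\la t\ra$-orbits in $X$, and put $L_{[a,b]}=\bigcup_{a\leq i\leq b}t^iL_0$. The finite sets $\{g|_{L_0} : g\in G_{(L_{[-n,-1]})}\}$ decrease with $n\geq1$, so they are constant for $n\geq n_0$. Choose $R$ so that $L_{[-n_0,0]}$ lies in an $R$-ball, and let $h$ be $R$-locally in $G$.

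Suppose $b-a>n_0$ and $h$ agrees with $g\in G$ on $L_{[a,b-1]}$. It agrees with some $g'\in G$ on $L_{[b-n_0,b]}$, and $g^{-1}g'$ fixes $L_{[b-n_0,b-1]}$. By the choice of $n_0$, some $k\in G_{(L_{[a,b-1]})}$ agrees with $g^{-1}g'$ on $t^bL_0$. Then $h=gk$ on $L_{[a,b]}$. By induction $h$ agrees with an element of $G$ on every finite set, so $h\in G$ as $G$ is closed.

(3) For large $R$, a map that is $R$-locally in $G$ lies in $G'$ and differs from an element of $G$ by an element of $G'$ fixing a large ball. Such an element lies in $G$.
\end{proof}

The induction in Section~\ref{sec:cover} concerns the following two properties. The first is a coarse form of Tits' independence property for groups acting on trees.

\begin{defn}
A model $(X,G)$ is \emph{independent} if, for all $P,P'\subset X$ with disjoint limit sets, there is a finite set $F\subset X$ such that each element of $G_{(F)}$ agrees on $P'$ with an element of $G_{(P)}$.
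\end{defn}

\begin{defn}
Let $\G,\La\leq G$ be lattices and let $U\leq G$ be a compact open subgroup. A non-empty finite $\G$-set $S$ with an equivariant map $S\to G/\La$ is \emph{$U$-balanced} if all fibers of $S\to U\bs G/\La$ have the same cardinality. The triple $(X,G,\G)$ has the \emph{Leighton property} if a $U$-balanced $\G$-set exists for all $\La$ and $U$.
\end{defn}

\begin{remark}\label{rem:balanced}
We will use three observations.
\begin{enumerate}
\item Compact subgroups act freely on $G/\La$. So a $U$-balanced set is $U'$-balanced for every compact open $U'\geq U$.
\item By taking disjoint copies, the Leighton property also gives balanced sets over any finite disjoint union of spaces $G/\La_j$.
\item If $g\La$ is in the image of $S$, then $\G\cap g\La g^{-1}$ has finite index in $\G$, and therefore also in $g\La g^{-1}$.
\end{enumerate}
\end{remark}

\subsection{The JSJ decomposition}

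Height does not increase on passing to subgroups. Groups of finite height are torsion-free, and the groups of height at most one are the free groups. If a finitely generated group has height exactly $n$, define its \emph{complexity} to be $2n$ if it has at most one end, and $2n+1$ otherwise.

\begin{prop}\label{prop:tree}
Let $(X,G)$ be a model with a non-trivial lattice $\G$ of finite height. There is an open subgroup $G_0\geq\G$ acting cocompactly, with open stabilizers, on a tree $T$ with at least one edge, such that every vertex stabilizer $\G_v$ has smaller complexity than $\G$ and one of the following holds.
\begin{enumerate}
\item[(a)] Every edge stabilizer $\G_e$ is trivial.
\item[(b)] The group $\G$ is one-ended and every $\G_e$ is infinite cyclic. There is an invariant set $V_1$ of vertices, containing exactly one endpoint of each edge, such that the groups $\G_u$ with $u\in V_1$ are infinite cyclic and pairwise intersect trivially.
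\end{enumerate}
\end{prop}

\begin{proof}
Suppose $\G$ has more than one end. By accessibility \cite{Dun85,TW93,KM08}, $G$ acts cocompactly on a tree with compact open edge stabilizers and with compactly generated vertex stabilizers having at most one end. This gives (a), with $G_0=G$.

Suppose $\G$ is a closed surface group. The kernel $K$ of the action of $G$ on $\p X\cong S^1$ is compact. It is also open, since a profinite group acting continuously on the circle has finite image. Let $G_0=K\G$. Through the projection $G_0\to\G$, this group acts on the tree dual to a two-sided non-separating simple closed curve. Subdividing the edges gives (b), with free vertex groups.

In the remaining case let $T$ be Bowditch's JSJ tree \cite{Bow98}, in its bipartite form as a tree of cylinders \cite[Section 9.5]{GL17}. It satisfies (b). Its vertices are determined by the limit sets of their stabilizers, and the homeomorphisms of $\p X$ act on $T$ by permuting these limit sets. So the stabilizers in $G$ are closed and of countable index, hence open. Each $\G_v$ is either free or elliptic in every cyclic splitting of $\G$. As $\G$ has height at least two, $\G_v$ has smaller height than $\G$ in both cases.
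\end{proof}

\subsection{Special cube complexes and Bourdon's buildings}

\begin{thm}\label{thm:wise}
\begin{enumerate}
\item \cite[Theorem 13.3]{Wis21} A hyperbolic group that splits as a finite graph of virtually compact special groups with virtually cyclic edge groups is virtually compact special.
\item \cite{HW08} A virtually compact special hyperbolic group is virtually torsion-free, and its quasi-convex subgroups are separable.
\item \cite{Ago13} A compact non-positively curved cube complex with hyperbolic fundamental group has a finite special cover.
\end{enumerate}
\end{thm}

For $q\geq3$, let $B_q$ be the following complex. It has vertices $v_j$ for $j\in\Z/6$, edges $e_{j,a}$ from $v_j$ to $v_{j+1}$ for $1\leq a\leq q$, and a hexagon $e_{1,a}e_{2,b}e_{3,a}e_{4,b}e_{5,a}e_{6,b}$ for each pair $(a,b)$. Every vertex link is the complete bipartite graph $K_{q,q}$, so the universal cover is Bourdon's building $I_{6,q}$. Dividing each hexagon into six squares makes $B_q$ a non-positively curved square complex, in which the union of the edges $e_{1,a}$ is locally convex.

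A real function $f$ on the vertices of a graph has \emph{finite $p$-energy} if $\sum|f(x)-f(y)|^p<\infty$, where the sum is over all edges $xy$.

\begin{thm}[\cite{Bou97,BP99,BP03}]\label{thm:bourdon}
Let $J$ be a finite-index subgroup of $\pi_1B_q$. Then $J$ is hyperbolic, $\p J$ is a Menger curve, and
\[\cdim\p J=1+\frac{\log(q-1)}{\operatorname{arccosh}2}.\]
If $1<p<\cdim\p J$, then $\ell_pH^1(J)=0$. That is, a function of finite $p$-energy on a Cayley graph of $J$ differs from a constant by an element of $\ell_p(J)$.
\end{thm}

Conformal dimension is finite for hyperbolic groups, is a quasi-isometry invariant, and does not increase on passing to quasi-convex subgroups.

\section{Construction of a common finite cover}\label{sec:cover}

The goal of this section is the following theorem.

\begin{thm}\label{thm:induction}
Let $(X,G)$ be a local model with a lattice $\G$ of finite height. Then $(X,G)$ is independent and $(X,G,\G)$ has the Leighton property.
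\end{thm}

Until the end of the section, $(X,G)$ is local with constant $R$, the lattice $\G$ is non-trivial and of finite height, and $G$ itself acts on a tree $T$ as in Proposition~\ref{prop:tree}.

\subsection{Vertex and edge spaces}

\begin{construction}\label{con:spaces}
The stabilizer of $x\in X$ is compact, so it has finite orbits in $T$. We may therefore choose finite subtrees $T_x\subset T$ with $T_{gx}=gT_x$ for $g\in G$, large enough that they cover $T$ and that $T_x\cap T_y\neq\emptyset$ for adjacent $x,y$. For a vertex or edge $c$ of $T$, put
\[X_c=\{x\in X: c\subset T_x\}.\]
Then $X_e=X_v\cap X_w$ if $e=vw$. There are finitely many $\G$-orbits of pairs $(x,c)$ with $x\in X_c$, so $\G_c$ has finitely many orbits in $X_c$. The groups $\G_c$ are quasi-convex \cite[Proposition 1.2]{Bow98}, so the sets $X_c$ are uniformly quasi-convex.

Replacing $T_x$ by the subtree $\bigcup_{d(x,y)\leq r}T_y$ replaces each $X_c$ by its $r$-neighborhood. Taking $r$ large, we arrange the following.
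\begin{enumerate}
\item[(X1)] Each $X_c$ spans a connected subgraph.
\item[(X2)] Each $R$-ball in $X$ lies in some $X_v$.
\item[(X3)] Each $X_e$ contains a finite set whose pointwise stabilizer fixes $e$.
\end{enumerate}
We may also arrange that a prescribed finite set lies in some $X_e$.

For a closed subgroup $H$ with $\G\leq H\leq G$, let $\ov H_c$ be the image of the stabilizer $H_c$ in $\Aut(X_c)$. By (X3) the kernel is the compact group $H_{(X_c)}$. So $(X_c,\ov H_c)$ is a model, and $\G_c$ embeds in $\ov H_c$ as a lattice.

The \emph{branch} beyond an oriented edge $e$ is the union of the $X_w$ over all $w$ on the terminal side of $e$. It meets the union of the other vertex spaces in $X_e$, and every path leaving it passes through $X_e$. Hence branches are uniformly quasi-convex.
\end{construction}

\begin{lemma}\label{lem:glue}
Suppose elements $g_v\in G$ are given for all $v\in VT$, with $g_v=g_w$ on $X_e$ for each edge $e=vw$. Then some $g\in G$ agrees with $g_v$ on $X_v$ for all $v$.
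\end{lemma}

\begin{proof}
The union of the restrictions is well defined since each $T_x$ is connected, and it is $R$-locally in $G$ by (X2).
\end{proof}

\begin{lemma}\label{lem:extend}
Let $\G\leq H\leq G$ with $H$ closed, and let $v\in VT$. For large $R'$, every map $h:X_v\to X_v$ that is $R'$-locally in $\ov H_v$ extends to an element of $G_v$ that agrees with an element of $H$ on each $X_w$ with $w\neq v$. In particular, $(X_v,\ov G_v)$ is local.
\end{lemma}

\begin{proof}
Choose $R'\geq R$ so that, for every edge $e$, the model $(X_e,\ov H_e)$ is local with constant $R'$ and the pointwise stabilizer of every $(R'-1)$-ball of $X_e$ fixes $e$. This is possible by Lemma~\ref{lem:local}(2), (X3) and cocompactness.

Let $e$ be an edge at $v$. For $x\in X_e$, choose $g_x\in H_v$ agreeing with $h$ on the $R'$-ball about $x$ in $X_v$. If $x,y\in X_e$ are adjacent, then $g_x^{-1}g_y$ fixes an $(R'-1)$-ball of $X_e$, and hence fixes $e$. Fix $x_0\in X_e$. By (X1) we get $g_{x_0}^{-1}g_x\in H_e$ for all $x\in X_e$. So $g_{x_0}^{-1}h$ restricts to a self-map of $X_e$ that is $R'$-locally in $\ov H_e$. Thus $h$ agrees on $X_e$ with some $g_e\in H_v$.

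Extend $h$ by $g_e$ on the branch beyond $e$, for each $e$ at $v$. The resulting map is $R$-locally in $G$ by (X2), so it lies in $G$. It fixes $v$ by (X3).
\end{proof}

\begin{lemma}\label{lem:special}
Suppose a group $\Delta$ and a hyperbolic group of finite height act geometrically on the same connected locally finite graph. Then $\Delta$ is virtually compact special.
\end{lemma}

\begin{proof}
We may assume that the graph $X$ is simplicial. Induct on the complexity of the group $\G$ of finite height; if $\G$ is trivial, then $\Delta$ is finite. Apply Proposition~\ref{prop:tree} to $\Aut(X)$. The subgroup $G_0$ is open and cocompact, so its preimage in $\Delta$ has finite index. This preimage acts cocompactly on $T$, and its stabilizers act geometrically on the graphs $X_c$. So its edge stabilizers are virtually cyclic, and its vertex stabilizers are virtually compact special by induction. Apply Theorem~\ref{thm:wise}(1).
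\end{proof}

\subsection{Independence}

\begin{prop}\label{prop:indep}
If every $(X_v,\ov G_v)$ is independent, then so is $(X,G)$.
\end{prop}

\begin{proof}
Let $P,P'$ have disjoint limit sets. Their intersection is finite, and we may remove it from $P'$ and later add it to $F$. So assume that $P$ and $P'$ have disjoint closures in the compact metric space $X\cup\p X$.

Let $T_0\subset T$ be a finite subtree containing $T_x$ for all $x$ in a large ball. The branches beyond the edges leaving $T_0$ avoid this ball and are uniformly quasi-convex, so they have small diameter in $X\cup\p X$. Add to $P$ every such branch that meets it, and do likewise for $P'$. If the ball is large enough, the closures remain disjoint.

Next let $E$ be the union of the $X_e$ over the edges of $T_0$. It has finite limit set, so its closure is compact and countable, hence totally disconnected. We may therefore divide this closure into two clopen sets and distribute $E$ between $P$ and $P'$ accordingly, keeping the closures of $P$ and $P'$ disjoint.

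For each vertex $v$ of $T_0$, independence of $(X_v,\ov G_v)$ gives a finite set $F_v$ for the pair $P\cap X_v$, $P'\cap X_v$. Let $F$ be a finite set containing these, such that $G_{(F)}$ fixes $T_0$. Given $g\in G_{(F)}$, we obtain for each $v\in T_0$ an element $g_v\in G_v$ that is the identity on $P\cap X_v$ and agrees with $g$ on $P'\cap X_v$. These agree on the edge spaces of $T_0$, because $E\subset P\cup P'$.

For $w$ beyond an edge leaving $T_0$ at $v$, put $g_w=1$ if the branch lies in $P$, put $g_w=g$ if it lies in $P'$, and put $g_w=g_v$ otherwise. Lemma~\ref{lem:glue} gives an element of $G$ that is the identity on the original set $P$ and agrees with $g$ on the original set $P'$.
\end{proof}

\subsection{Periodicity along the two-ended vertex spaces}

\begin{prop}\label{prop:periodic}
Suppose $T$ is of type \textup{(b)}, that $(X,G)$ is independent, and that $(X_u,\ov G_u,\G_u)$ has the Leighton property for all $u\in V_1$. Let $\La\leq G$ be a lattice and let $U\leq G$ be compact and open. Then there is a closed subgroup $H$ with $\G\leq H\leq G$ and the following properties.
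\begin{enumerate}
\item $UH=G$, and $H$ contains a conjugate of $\La$.
\item $H_{(X_e)}$ is open in $H$ for every edge $e$.
\item An element of $G$ that agrees with an element of $H$ on each $X_u$, $u\in V_1$, lies in $H$.
\end{enumerate}
\end{prop}

\begin{proof}
For $u\in V_1$ the groups $\G_u$ and $\La_u$ are infinite cyclic. For sufficiently divisible $L$, let $\G_u^L$ and $\La_u^L$ be the images in $\Aut(X_u)$ of their unique subgroups with exactly $L$ orbits in $X_u$. Call $g\in G$ \emph{$L$-periodic at $u$} if the map $g:X_u\to X_{gu}$ conjugates $\G_u^L$ onto $\La_{gu}^L$. This depends only on $g|_{X_u}$, by (X3). It is preserved by passing to a multiple of $L$ and by multiplying $g$ on the left by $\La$.

\emph{Step 1. For each $r$ there is $L$ with the following property: for all $u\in V_1$, $y\in X_u$ and $g\in G$, some $k\in G$ fixing the $r$-ball about $y$ makes $gk$ $L$-periodic at $u$.}

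Let $V$ be the subgroup of $G_u$ fixing that ball. It is compact and open, and so is its image in $\ov G_u$. Apply the Leighton property to this image and the lattice $g^{-1}\La_{gu}g$. A balanced set meets every double coset, so by Remark~\ref{rem:balanced}(3) there is $k\in V$ such that $(gk)^{-1}\La_{gu}(gk)$ and $\G_u$ have commensurable images in $\ov G_u$. Then $gk$ is $L$-periodic at $u$ for some $L$. There are finitely many $\G$-orbits of pairs $(u,y)$, and for each pair finitely many double cosets $\La gV$. So one $L$ works in all cases.

\emph{Step 2. For each finite $F\subset X$ there is $L$ such that every $g\in G$ agrees on $F$ with an element that is $L$-periodic at every $u\in V_1$.}

Fix $o\in F$. Enumerate $V_1$ as $u_1,u_2,\dots$ so that $d(o,X_{u_j})$ is non-decreasing, and let $y_j\in X_{u_j}$ be a nearest point to $o$. For $y\in X_u$ and $c>0$, let $P_c(u,y)$ be the set of vertices of $X$ that have a nearest point in $X_u$ within distance $c$ of $y$. We claim that for some $c$,
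\begin{equation}\label{eq:earlier}
F\cup X_{u_1}\cup\dots\cup X_{u_{j-1}}\subset P_c(u_j,y_j)\quad\text{for all }j.
\end{equation}
For $F$ this holds because projections are coarsely Lipschitz. Let $i<j$, and let $z$ be a nearest point to $y_i$ in $X_{u_j}$. There is a uniform constant $c_0$ such that, if $d(y_j,z)>c_0$, then
\[d(o,y_i)\geq d(o,y_j)+d(y_j,z)-c_0>d(o,y_j).\]
This contradicts the choice of order, so $d(y_j,z)\leq c_0$. The groups $\G_u$ form finitely many conjugacy classes and pairwise intersect trivially, so the projection of $X_{u_i}$ to $X_{u_j}$ has uniformly bounded diameter. This proves \eqref{eq:earlier}.

The sets $P_c(u,y)$ and $X_u$ have disjoint limit sets. By independence and cocompactness, there is $r$ such that, for all $(u,y)$, each element of $G$ fixing the $r$-ball about $y$ agrees on $X_u$ with an element fixing $P_c(u,y)$ pointwise. Take $L$ from Step~1 for this $r$.

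Put $g_0=g$. Given $g_{j-1}$, we can now choose $k_j$ fixing $P_c(u_j,y_j)$ pointwise so that $g_j=g_{j-1}k_j$ is $L$-periodic at $u_j$. By \eqref{eq:earlier}, $g_j$ agrees with $g$ on $F$ and with $g_i$ on $X_{u_i}$ for all $i<j$. Any limit point of $(g_j)$ is the required element.

\emph{Step 3. The subgroup $H$.}

Choose $F$ with $G_{(F)}\leq U$, and take $L$ from Step~2. The set $\Pi$ of elements that are $L$-periodic at every $u\in V_1$ satisfies $\Pi U=G$. Let $H$ consist of the elements $h\in G$ that conjugate $\G_u^L$ onto $\G_{hu}^L$ for all $u\in V_1$. This is a closed subgroup containing $\G$, and it satisfies (3). For $g\in\Pi$ we have $\Pi=gH$ and $g^{-1}\La g\leq H$. Hence $HU=G$, and (1) follows by taking inverses.

For (2), let $u\in V_1$ be an endpoint of $e$, let $t$ generate $\G_u^L$, and let $L_0$ be a set of representatives of its orbits in $X_u$. An element of $H_u$ fixing $L_0\cup tL_0$ normalizes $\la t\ra$ and cannot invert $t$. So it commutes with $t$, and therefore fixes $X_u\supset X_e$ pointwise.
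\end{proof}

\subsection{Gluing}

\begin{prop}\label{prop:gluing}
Let $H\leq G$ be a closed subgroup containing lattices $\G$ and $\La$, and put $N_c=H_{(X_c)}$. Assume that Lemma~\ref{lem:glue} holds with $H$ in place of $G$, that each $N_e$ is open in $H$, and that each $(X_v,\ov H_v,\G_v)$ has the Leighton property. Then there is a finite $\G$-set over $H/\La$ that is $N_e$-balanced for every edge $e$.
\end{prop}

\begin{proof}
Put $\Omega=H/\La$ and $\Omega_c=N_c\bs\Omega$. The sets $\Omega_e$ are finite, and there are natural maps $\Omega_v\to\Omega_e$ for $v\in e$.

We claim that every family $(\omega_v\in\Omega_v)_{v\in VT}$ that is compatible over the edges comes from a unique point of $\Omega$. Write $\omega_v=N_vg_v\La$. Working outward from one vertex of $T$, multiply the $g_v$ on the right by elements of $\La$ so that $N_eg_v=N_eg_w$ for each edge $e=vw$. Then $g_v^{-1}=g_w^{-1}$ on $X_e$, and gluing these inverses gives $g\in H$ with $g\in N_vg_v$ for all $v$. For uniqueness, suppose $g'\in N_vg\lambda_v$ for all $v$, where $\lambda_v\in\La$. As $\La$ acts freely on $X$, we have $\lambda_v=\lambda_w$ for adjacent $v,w$. Hence $g'\in g\La$, and the claim is proved.

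Let $v$ range over representatives of the $\G$-orbits of vertices. The space $\Omega_v$ is a finite disjoint union of quotients of $\ov H_v$ by lattices. Let $U_v$ be the intersection of the groups $N_e$ over representatives of the $\G_v$-orbits of edges at $v$. This is a compact open subgroup of $H_v$ containing $N_v$. By Remark~\ref{rem:balanced}, there is a finite $\G_v$-set $S_v\to\Omega_v$ such that $S_v\to\Omega_e$ has fibers of constant size for each representative $e$. By equivariance the same holds for every edge $e$ at $v$. Taking disjoint copies, assume that all $S_v$ have the same cardinality.

By Lemma~\ref{lem:special} and Theorem~\ref{thm:wise}(2), cyclic subgroups of $\G$ are separable. So there is a finite-index normal subgroup $\G^0\lhd\G$ such that $\G^0\cap\G_e$ acts trivially on $S_v$ whenever $v\in e$. Replace $S_v$ by $S_v\times\G/\G^0$ with the diagonal action. Then extend the family of sets $S_v\to\Omega_v$ equivariantly to all vertices of $T$.

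For an edge $e=vw$, the finite group $C=\G_e/(\G^0\cap\G_e)$ acts freely on both $S_v$ and $S_w$. The fibers of these two sets over a point $\omega\in\Omega_e$ are free $C_\omega$-sets of the same cardinality. Hence there is a $\G_e$-equivariant bijection $\theta_e:S_v\to S_w$ over $\Omega_e$. Choose these bijections for orbit representatives of edges, and extend equivariantly.

Let $S$ be the set of families $(s_v)_{v\in VT}$ with $\theta_e(s_v)=s_w$ for all edges. Since $T$ is a tree, each projection $S\to S_v$ is bijective. The group $\G$ acts on $S$, and the claim gives an equivariant map $S\to\Omega$. The composite $S\to\Omega_e$ factors through $S_v$ for $v\in e$, so its fibers have constant size.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:induction}]
We induct on the complexity of $\G$. If $\G$ is trivial, then $X$ is finite and both statements are clear. Otherwise take $G_0$ and $T$ from Proposition~\ref{prop:tree}. The model $(X,G_0)$ is local by Lemma~\ref{lem:local}(3). Both properties pass from the open subgroup $G_0$ to $G$; for the Leighton property, shrink $U$ into $G_0$ and use Remark~\ref{rem:balanced}. So assume $G=G_0$.

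The models $(X_v,\ov G_v)$ are local by Lemma~\ref{lem:extend}, so they have both properties by induction. Proposition~\ref{prop:indep} shows that $(X,G)$ is independent.

Given $\La$ and $U$, carry out Construction~\ref{con:spaces} so that $G_{(X_{e_0})}\leq U$ for some edge $e_0$. In type (a) the edge spaces are finite, and Proposition~\ref{prop:gluing} applies with $H=G$.

In type (b), take $H$ from Proposition~\ref{prop:periodic}, and let $\La'=g^{-1}\La g\leq H$. By part (3) of that proposition, Lemma~\ref{lem:glue} holds for $H$. The model $(X_v,\ov H_v)$ is local: for $v\in V_1$ by Lemma~\ref{lem:local}(2), and for $v\notin V_1$ by Lemma~\ref{lem:extend} and part (3). So it has the Leighton property by induction. Proposition~\ref{prop:gluing} gives a $(U\cap H)$-balanced $\G$-set over $H/\La'$. Since $UH=G$, the equivariant map $h\La'\mapsto hg^{-1}\La$ induces a bijection
\[(U\cap H)\bs H/\La'\longrightarrow U\bs G/\La.\]
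So this $\G$-set is $U$-balanced over $G/\La$.
\end{proof}

\section{Construction of incommensurable lattices}\label{sec:counter}

The notation of this section is independent of that of Section~\ref{sec:cover}.

\subsection{A Rips complex}

Let $Q=\la a,t\mid ta^2t^{-1}=a^3\ra$ and $s=[a,tat^{-1}]$. The group $Q$ is torsion-free, and $s\neq1$ by Britton's lemma. In a finite quotient, $a^2$ and $a^3$ have the same order, so each generates $\la a\ra$, and $s$ dies. Thus $s$ lies in every finite-index subgroup of $Q$.

The next lemma is Wise's version \cite{Wis98} of the Rips construction \cite{Rip82}.

\begin{lemma}\label{lem:rips}
There is a compact non-positively curved square complex $X$ such that $\G=\pi_1X$ is hyperbolic and maps onto $Q$ with finitely generated kernel $N$. The group $N$ is not virtually cyclic, and a finite-index subgroup of $\G$ fixes a vertex whenever it acts on a tree with cyclic edge stabilizers.
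\end{lemma}

\begin{proof}
Take generators $a,t,x_1,\dots,x_m$ and relations $u=w_u$, where $u$ runs over the word $ta^2t^{-1}a^{-3}$ and the words $zx_iz^{-1}$ with $z\in\{a^{\pm1},t^{\pm1}\}$. Here $w_u$ is a positive word of length $2|u|+8$ in the $x_i$, and no two-letter subword occurs twice among the $w_u$. For large $m$, such words can be cut from a de Bruijn word of length $m^2$. The subgroup $N=\la x_1,\dots,x_m\ra$ is normal, with quotient $Q$.

Build the $2$-cell of $u=w_u$ from a row of $|u|+2$ regular right-angled hyperbolic pentagons standing on a geodesic, and read $u$ along the middle $|u|$ edges of that side. Every corner at a letter $a^{\pm1}$ or $t^{\pm1}$ has angle $\pi$. The other corners have angle at least $\pi/2$ and form a simple bipartite graph in the link. So the link has girth at least $2\pi$, and $\G$ is hyperbolic. Divide each pentagon into five squares to get $X$.

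As $Q$ is not hyperbolic, $N$ is a non-trivial normal subgroup of a torsion-free non-elementary hyperbolic group, so it is not virtually cyclic. Suppose a finite-index subgroup $\G'$ acts minimally on a tree with an edge $e$, with cyclic edge stabilizers. The normal subgroup $N'=N\cap\G'$ cannot fix a vertex, since it would then fix the whole tree. Being finitely generated, it acts cocompactly. So $N'\G'_e$ has finite index in $\G'$, and $Q$ is virtually cyclic, a contradiction.
\end{proof}

Let $M\leq\G$ be the preimage of $\la s\ra$, which is finitely generated, and let $\chi:M\to\la s\ra/\la s^2\ra\cong\Z/2$ be the projection. Every finite-index subgroup of $\G$ contains a preimage of $s$, so
\begin{equation}\label{eq:chi}
\chi(M\cap\G')\neq0\quad\text{for every finite-index subgroup }\G'\leq\G.
\end{equation}

\subsection{A graph and its covers}

\begin{construction}\label{con:Y}
Choose a finite connected simplicial graph $Y_0$ and a combinatorial map $Y_0\to X$ such that $\pi_1Y_0$ has image $M$; a subdivided rose will do. Orient its edges. Define a bipartite graph $Y$ whose vertices are called \emph{points} and \emph{triples}. The points are the pairs $(c,i)$, where $c$ is a vertex or edge of $Y_0$ and $i\in\Z/7$. The triples are the sets
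\[\{(y,i),\ (y',j),\ (e,i+j)\},\]
where $e$ is an edge from $y$ to $y'$ and $i,j\in\Z/7$. Each triple is joined to its three points. Two points lie in at most one triple, and each point lies in at least seven triples.

Map $Y\to Y_0\to X$ by sending the edge that joins the above triple to $(y',j)$ onto $e$, and collapsing the other two edges at the triple to $y$. In a cover of $Y$ we again speak of points and triples, and we call the image of such a vertex in $Y$ its \emph{label}.
\end{construction}

\begin{lemma}\label{lem:Y}
Let $F$ be a set of at most three points of $Y$, and let $Y-F$ be obtained by deleting these points and all triples that contain one of them. Then $Y-F$ is connected and its fundamental group maps onto $M$.
\end{lemma}

\begin{proof}
The triples over an edge $e=yy'$ involve three classes of seven points, indexed by $y$, $y'$ and $e$. Any two points in different classes lie in exactly one of these triples. Given two points of these classes outside $F$, choose a class containing neither. Each of the two points loses at most three triples, so some point of the chosen class shares a surviving triple with both. Hence the part of $Y-F$ over $e$ is connected, and it meets all three classes. The lemma follows.
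\end{proof}

\begin{construction}\label{con:Yn}
Let $Y^\chi\to Y$ be the double cover defined by $\pi_1Y\to M\to\Z/2$. For $n\geq1$, let $X_n\to X$ be the $n$-fold cyclic cover defined by the exponent sum of $t$. This exponent sum vanishes on $M$, so $Y\times_XX_n$ consists of $n$ copies of $Y$. Let $Y_n\to Y\times_XX_n$ be the double cover that is $Y^\chi$ over one copy and is trivial over the others.

Loops in $Y\times_X\wt X$ are null-homotopic in $X$, so the pullback of this double cover to $Y\times_X\wt X$ is trivial. Thus, as a graph with maps to $Y$ and to $\wt X$,
\begin{equation}\label{eq:W}
Y_n\times_{X_n}\wt X\ \cong\ W:=(Y\times_X\wt X)\times\{0,1\}\quad\text{for every }n.
\end{equation}
\end{construction}

\begin{lemma}\label{lem:proportion}
Let $\widehat X\to X_n$ be a connected finite cover, and let $\widehat Y=Y_n\times_{X_n}\widehat X$. The components of $\widehat Y$ whose covering map to $Y$ factors through $Y^\chi$ contain exactly $1/n$ of the vertices of $\widehat Y$.
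\end{lemma}

\begin{proof}
The components lying over $Y^\chi\subset Y_n$ factor through it, and they contain $1/n$ of the vertices. The fundamental group of any other component is the preimage in $\pi_1Y$ of a finite-index subgroup of $\G$. By \eqref{eq:chi}, that component does not factor through $Y^\chi$.
\end{proof}

\begin{lemma}\label{lem:W}
\begin{enumerate}
\item If at most three points are deleted from $W$, then every remaining point lies in an infinite component.
\item Let $x$ be a point of $Y$, let $S$ be a finite set of points of $W$, and let $f\notin S$ be a point of $W$. Suppose that every triple which meets $S$, and whose label does not contain $x$, lies in $S\cup\{f\}$. Then every point of $S$ has label $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $F$ as in Lemma~\ref{lem:Y}, every component of the preimage of $Y-F$ in $W$ is infinite, since $M$ is infinite.

(1) Let $F$ be the set of labels of the deleted points. A remaining point either has label outside $F$, or shares a triple with a point that does.

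(2) Let $F$ consist of $x$ and the label of $f$. If a point of $S$ had label outside $F$, then $S$ would contain all points of an infinite component of the preimage of $Y-F$. So all labels of points of $S$ lie in $F$. Suppose some point of $S$ has label other than $x$. It lies in a triple whose label does not contain $x$. The other two points of that triple have labels outside $F$, so they are not in $S\cup\{f\}$, a contradiction.
\end{proof}

\subsection{Construction of the square complexes}

\begin{construction}\label{con:Z}
Let $X'\to X$ be a connected cover, and let $Y'\to Y$ be a cover together with a lift $Y'\to X'$ of $Y\to X$. Form $D(X',Y')$ from two copies of $X'$ by adding, for each point of $Y'$, an edge joining the two copies of its image. Call these edges \emph{bridges}.

A triple $h$ of $Y'$ maps onto an edge of $X'$. The two copies of this edge and the three bridges of $h$ define a map $\Theta\to D(X',Y')$, where $\Theta$ is the theta graph with arcs of lengths $1$, $1$ and $3$. This map is a local isometry, since bridges lie in no squares. The graph $\Theta$ is bipartite and has a proper edge coloring with three colors. So we may fix an immersion of $\Theta$ into $e_{1,1}\cup e_{1,2}\cup e_{1,3}\subset B_q$. After one cubical subdivision of $\Theta$ and $D(X',Y')$, both maps are local isometries of square complexes.

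Put $D_n=D(X_n,Y_n)$. By \eqref{eq:W}, every $D_n$ is covered by $D(\wt X,W)$, so these complexes have a common universal cover $\wt D$. It is hyperbolic, since $A_n=\pi_1D_n$ is a free product of two copies of $\pi_1X_n$ and a free group.

Let $d$ be the largest number of triples through a point of $Y$, and fix $p$ with $2^p>6d$. Assign distinct integers $q(h)\geq3$ to the triples $h$ of $Y$, so large that
\begin{equation}\label{eq:q}
\cdim\p\wt B_{q(h)}>\max\{p,\ \cdim\p\wt D\}.
\end{equation}
For a triple in a cover of $Y$, let $q(h)$ be the integer assigned to its label. Form $Z(X',Y')$ by taking, for each triple $h$ of $Y'$, a new copy of $B_{q(h)}$ and joining it to $D(X',Y')$ by $\Theta\times[0,1]$ along the two maps above. This is a non-positively curved square complex.

Put $Z_n=Z(X_n,Y_n)$ and $\La_n=\pi_1Z_n$. By \eqref{eq:W}, every $Z_n$ is covered by $Z(\wt X,W)$. So the compact complexes $Z_n$ have a common universal cover $\wt Z$.
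\end{construction}

\begin{notation}\label{not:trees}
Fix $n$, and write $A=A_n$ and $\La=\La_n$. Collapsing each copy of $\wt X$ in $\wt D$ to a vertex gives an $A$-tree $T$ whose edges are the bridges. Its edge stabilizers are trivial, and its vertex stabilizers $A_v$ are copies of $\pi_1X_n$.

Each elevation to $\wt D$ of one of the maps $\Theta\to D_n$ projects to a trivalent subtree of $T$, which we call a \emph{strand}. A strand has a label, namely that of the corresponding triple. Its stabilizer is free of rank two, acts freely on $T$, and acts cocompactly on the strand.

For $v\in VT$, let $W_v$ be the incidence graph of the edges at $v$ and the strands through $v$. It is $A_v$-equivariantly isomorphic to $Y_n\times_{X_n}\wt X\cong W$, with edges as points and strands as triples. Two points of $W_v$ lie in at most one triple. Hence distinct strands share at most one edge, and their stabilizers intersect trivially.

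Let $\cT$ be the Bass--Serre tree of the decomposition of $Z_n$ into $D_n$ and the complexes $B_{q(h)}$. It is bipartite, with \emph{$A$-vertices} and \emph{$B$-vertices}. The edges at an $A$-vertex correspond to the strands of the associated copy of $T$. So every path of length three in $\cT$ has trivial stabilizer. The edge groups are quasi-convex in the hyperbolic vertex groups, so $\La$ is hyperbolic by the combination theorem \cite{BF92}. The vertex spaces are convex in $\wt Z$, so the vertex groups are quasi-convex in $\La$.
\end{notation}

\subsection{Properties of the splitting}

\begin{lemma}\label{lem:nosplit}
Let a finite-index subgroup $H\leq A$ act on a tree $T'$. Suppose that the stabilizer $H_\tau$ of every strand $\tau$ fixes a vertex of $T'$, and that every edge stabilizer of $T'$ is cyclic or stabilizes a strand. Then $H$ fixes a vertex of $T'$.
\end{lemma}

\begin{proof}
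Each $H_v$ meets the edge stabilizers of $T'$ in cyclic groups, so it fixes a vertex of $T'$ by Lemma~\ref{lem:rips}. Hence there is an equivariant map $\sigma$ from the vertices and strands of $T$ to $VT'$. Fix an edge of $T'$, with stabilizer $E$, and color each vertex and strand by the side of this edge on which its image lies. It suffices to show that all vertices of $T$ have the same color, for then $\sigma$ is constant on $VT$.

Call a pair $(v,\tau)$ with $v\in\tau$ \emph{bad} if $v$ and $\tau$ have different colors. There are finitely many $H$-orbits of incident pairs, and each pair determines a finite path in $T'$. So there are finitely many $E$-orbits of bad pairs. Choose an $E$-invariant subtree $T_0\subset T$ that is a strand, an axis of $E$, or a vertex. The stabilizer $E_v$ of a vertex $v$ is trivial unless $T_0=\{v\}$.

Suppose there is a bad pair $(v,\tau)$ with $\tau\neq T_0$, and choose one with $v$ as far from $T_0$ as possible. Let $F$ be the set of edges at $v$ that lie in $T_0$ or lead toward it, so $|F|\leq3$. If an edge $vv'$ is not in $F$, then $v'$ is farther from $T_0$, so all strands containing this edge have the color of $v'$. Thus all triples in a component of $W_v\smallsetminus F$ have the same color.

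Since $\tau\neq T_0$, the triple $\tau$ has a point outside $F$. By Lemma~\ref{lem:W}(1), its component is infinite. Every triple of this component forms a bad pair with $v$, so these triples lie in finitely many $E_v$-orbits. This is impossible if $E_v$ is trivial. Otherwise $E$ is cyclic and $F$ is empty, and we have a whole component of $W_v$. Its stabilizer in $H_v$ acts freely and contains a finite-index subgroup of $N$. This stabilizer is covered by finitely many cosets of $E$, which contradicts Lemma~\ref{lem:rips}.

So no strand other than $T_0$ is part of a bad pair. Every edge of $T$ lies in such a strand, so adjacent vertices have the same color.
\end{proof}

\begin{prop}\label{prop:menger}
The boundary of $\La$ is a Menger curve.
\end{prop}

\begin{proof}
Let $\La$ act on a tree with cyclic edge stabilizers. The Menger curve is connected and has no local cut points, so each $\pi_1B_q$ fixes a vertex \cite{Bow98}. By Lemma~\ref{lem:nosplit}, so does $A$. The edge groups of $\cT$ are not cyclic, so adjacent vertex groups of $\cT$ fix the same vertex. Hence $\La$ does not split over a cyclic subgroup.

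As $\La$ has cohomological dimension two, $\p\La$ has dimension one \cite{BM91}. By \cite{KK00}, the one-dimensional boundary of a hyperbolic group with no such splitting is a circle, a Sierpi\'nski carpet or a Menger curve. Since $\p\La$ contains the non-planar set $\p\wt B_q$, it is a Menger curve.
\end{proof}

\begin{lemma}\label{lem:energy}
Let $\tau_0\neq\tau_1$ be strands in a copy of $\wt D\subset\wt Z$. There is a function of finite $p$-energy on the $1$-skeleton of $\wt Z$ that equals $0$ on the part of $\wt Z$ beyond $\tau_0$ and equals $1$ on the part beyond $\tau_1$.
\end{lemma}

\begin{proof}
Choose a vertex of $\tau_0$ outside $\tau_1$, and let $oo'$ be the last edge of the geodesic in $T$ from this vertex to $\tau_1$, with $o'\in\tau_1$. Root $T$ at $o$, and let $o_\tau$ be the vertex of a strand $\tau$ nearest to $o$. Then $o_{\tau_1}=o'$, while $o_{\tau_0}$ lies on the same side of $oo'$ as $o$.

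Define $f:VT\to[0,1]$ outward from the root, starting with $f(o)=0$ and $f(o')=1$. Let $v$ be another vertex, with parent $u$. At most one strand $\tau\ni v$ satisfies $d(v,o_\tau)\geq2$, since such a strand contains the last two edges of $[o,v]$. Put
\[f(v)=\begin{cases}
\tfrac12\bigl(f(u)+f(o_\tau)\bigr)&\text{if there is such a $\tau$ and }d(v,o_\tau)=2,\\
f(o_\tau)&\text{if there is such a $\tau$ and }d(v,o_\tau)\geq3,\\
f(u)&\text{if there is no such }\tau.
\end{cases}\]
Then $f(o_{\tau_0})=0$ and $f(o_{\tau_1})=1$.

An edge other than $oo'$ on which $f$ is not constant is the second or third edge of a path in some strand $\tau$ starting at $o_\tau$. The absolute change of $f$ on it is half the absolute change on the first edge of that path. Each edge arises as this first edge for at most $6d$ others. So the $p$-energy of $f$ is at most $\sum_{k\geq0}(6d\cdot2^{-p})^k<\infty$.

Pull $f$ back to $\wt D$, giving the midpoint of a bridge the value at its end nearer to $o$. Extend by the constant $f(o_\tau)$ to all vertices of $\wt Z$ beyond each strand $\tau$. The only new contributions to the energy come from edges leaving $\wt D$ over vertices $v\in\tau$ with $1\leq d(v,o_\tau)\leq2$. There are boundedly many for each $\tau$, and each contributes at most as much as the first edge of $[o_\tau,v]$. Since an edge of $T$ lies in at most $d$ strands, the energy remains finite.
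\end{proof}

\subsection{Commensurability}

Suppose $\phi:H\to H'$ is an isomorphism between finite-index subgroups of $\La_n$ and $\La_{n'}$. We use primes for the objects associated with $n'$.

\begin{prop}\label{prop:vertexgroups}
There are $A$-vertices $\alpha\in\cT$ and $\alpha'\in\cT'$ with $\phi(H_\alpha)=H'_{\alpha'}$, and a label-preserving bijection $\tau\mapsto\tau'$ between the strands at $\alpha$ and at $\alpha'$, with $\phi(H_\tau)=H'_{\tau'}$.
\end{prop}

\begin{proof}
Let $b\in\cT$ be a $B$-vertex, and let $J=\phi(H_b)$, a quasi-convex subgroup of $\La_{n'}$. Suppose that $J$ fixes no vertex of $\cT'$. Then it contains a hyperbolic element $g$, whose axis passes through an $A$-vertex along edges corresponding to two distinct strands. Compose the function of Lemma~\ref{lem:energy} for these strands with an orbit map $J\to\wt Z$. The result has finite $p$-energy, and it takes the values $0$ and $1$ on $g^{k}$ and $g^{-k}$, in some order, for all large $k$. This contradicts Theorem~\ref{thm:bourdon} and \eqref{eq:q}.

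So $J$ fixes a vertex $b'$. By \eqref{eq:q} and the monotonicity of conformal dimension, $b'$ is a $B$-vertex. It is unique, since edge stabilizers are free and $J$ is not. Applying the same argument to $\phi^{-1}$ shows that $b\mapsto b'$ is a bijection with $\phi(H_b)=H'_{b'}$. It preserves the integers $q(h)$ by Theorem~\ref{thm:bourdon}, so it preserves labels.

Now let $\alpha$ be an $A$-vertex, and let $H_\alpha$ act on $\cT'$ through $\phi$. Each strand stabilizer lies in some $H_b$, so it fixes a vertex. Each edge stabilizer lies in some $H_\alpha\cap H_b$, so it stabilizes a strand. By Lemma~\ref{lem:nosplit}, $H_\alpha$ fixes a vertex $\alpha'$ of $\cT'$. As $H_\alpha$ is not free, $\alpha'$ is unique and is not a $B$-vertex. By symmetry $\phi(H_\alpha)=H'_{\alpha'}$.

Finally, $b$ is adjacent to $\alpha$ if and only if $H_\alpha\cap H_b\neq1$, and then this intersection is the stabilizer of the corresponding strand. So $b\mapsto b'$ gives the required bijection of strands.
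\end{proof}

Let $T$ and $T'$ be the trees associated with $\alpha$ and $\alpha'$.

\begin{prop}\label{prop:treeiso}
There is a $\phi$-equivariant isomorphism $\sigma:T\to T'$ with $\sigma(\tau)=\tau'$ for every strand $\tau$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:rips}, each $\phi(H_v)$ fixes a vertex $\sigma(v)\in T'$. This vertex is unique, as edge stabilizers are trivial. By symmetry, $\sigma:VT\to VT'$ is an equivariant bijection.

Fix an edge $e'$ of $T'$, and color $v\in VT$ by the side of $e'$ containing $\sigma(v)$. Let $E$ be the set of edges of $T$ whose endpoints have different colors. It is non-empty. It is finite, because $H_\alpha$ has finitely many orbits of edges in $T$ and $e'$ has trivial stabilizer. We will show that $|E|=1$.

Call a strand of $T$ \emph{mixed} if it has infinitely many vertices of each color. The set $\sigma(V\tau)$ and the strand $\tau'$ lie in a subtree of $T'$ on which $H'_{\tau'}$ acts freely and cocompactly. This subtree is obtained from $\tau'$ by attaching finite trees, and $\sigma(V\tau)$ is coarsely dense in it. So $\tau$ is mixed if and only if $e'\subset\tau'$. Let $x\in Y$ be the label of $e'$. It follows that the labels of the mixed strands are exactly the triples of $Y$ containing $x$, each occurring once.

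Suppose $|E|\geq2$, and let $T_0$ be the finite subtree spanned by $E$. Its terminal edges belong to $E$. Let $v$ be a non-terminal vertex of $T_0$ at which at most one edge of $T_0$ is non-terminal. Let $S$ be the set of terminal edges at $v$. Let $f$ be the non-terminal edge at $v$ if there is one, and otherwise any edge at $v$ outside $S$. Regard these edges as points of $W_v$.

All vertices beyond an edge of $S$ have the color opposite to that of $v$. All vertices beyond an edge at $v$ outside $S\cup\{f\}$ have the color of $v$. So a triple that meets $S$ and does not lie in $S\cup\{f\}$ is a mixed strand, and its label contains $x$. By Lemma~\ref{lem:W}(2), every point of $S$ has label $x$.

Let $e\in S$. A triple through $e$ has two other points. Neither has label $x$, so neither is in $S$, and at most one is $f$. Thus every strand containing $e$ is mixed. Comparing labels, these are all the mixed strands.

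At least two edges $e$ arise in this way: either $T_0$ is a star, or there are at least two choices of $v$. So all the mixed strands, of which there are at least seven, share two edges. This contradiction shows that $|E|=1$.

Therefore $\sigma$ pulls back the partition of $VT'$ defined by an edge to the partition of $VT$ defined by an edge. The same holds for $\sigma^{-1}$. The distance between two vertices is the number of edges separating them, so $\sigma$ is an isomorphism. It sends the minimal subtree $\tau$ of $H_\tau$ to the minimal subtree $\tau'$ of $H'_{\tau'}$.
\end{proof}

\begin{thm}\label{thm:incomm}
If $\La_n$ and $\La_{n'}$ are abstractly commensurable, then $n=n'$.
\end{thm}

\begin{proof}
For $v\in VT$, the map $\sigma$ induces a $\phi$-equivariant isomorphism $W_v\to W_{\sigma(v)}$ that preserves the labels of triples. It also preserves the label of each point, which is determined by the labels of two triples through it. So $H_v\bs W_v$ and $H'_{\sigma(v)}\bs W_{\sigma(v)}$ are isomorphic as covers of $Y$. These are the pullbacks of $Y_n$ and $Y_{n'}$ to finite covers of $X_n$ and $X_{n'}$. Lemma~\ref{lem:proportion} gives $1/n=1/n'$.
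\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Isomorphic finite-index subgroups act on the same Cayley graph, so (2) implies (1). Assume (1). Passing to finite-index subgroups, we may suppose that $\G$ has finite height and that $\G$ and $\G'$ act geometrically on a proper geodesic space, with isometry group $I$. If $\G$ is elementary the conclusion is clear.

Otherwise $I$ is a non-amenable hyperbolic locally compact group. By \cite[Proposition 5.10]{CCMT15}, its quotient by a compact normal subgroup is either a virtually connected simple Lie group of rank one or totally disconnected.

In the first case both groups act geometrically on a rank one symmetric space, and $\p\G$ is a sphere. Since $\G$ splits over a cyclic subgroup, this sphere is a circle \cite{Bow98}. So both groups act geometrically on $\Hy^2$. They are then virtually closed hyperbolic surface groups, and hence commensurable.

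In the second case both groups act geometrically on a Cayley--Abels graph $X$ of the quotient \cite{KM08}. By Lemma~\ref{lem:special} and Theorem~\ref{thm:wise}(2), $\G'$ has a torsion-free subgroup $\La$ of finite index. Then $\G$ and $\La$ embed as lattices in $\Aut(X)$, and this model is local by Lemma~\ref{lem:local}(1). By Theorem~\ref{thm:induction} and Remark~\ref{rem:balanced}(3), $\G$ is commensurable with a conjugate of $\La$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:leighton}]
Let $G$ be the automorphism group of the common universal cover $\wt K$, and let $X$ be the $1$-skeleton of $\wt K$. The model $(X,G)$ is local, since a map that is $R$-locally in $G$ for large $R$ defines a self-covering of $\wt K$. By Lemma~\ref{lem:special}, both deck groups are virtually torsion-free. Theorem~\ref{thm:induction} gives $g\in G$ such that $\pi_1K\cap g(\pi_1K')g^{-1}$ has finite index in both groups. The quotient of $\wt K$ by this intersection is a common finite cover.
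\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
The compact non-positively curved square complexes $Z_n$ of Construction~\ref{con:Z} have a common universal cover. Their fundamental groups are hyperbolic by Notation~\ref{not:trees}, have Menger curve boundary by Proposition~\ref{prop:menger}, and are pairwise incommensurable by Theorem~\ref{thm:incomm}. By Theorem~\ref{thm:wise}(3), each $Z_n$ has a finite special cover $\widehat Z_n$, and these covers have the same properties.
\end{proof}

\begin{thebibliography}{CCMT15}

\bibitem[Ago13]{Ago13} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013).

\bibitem[BEW15]{BEW15} C. Banks, M. Elder and G. Willis, \emph{Simple groups of automorphisms of trees determined by their actions on finite subtrees}, J. Group Theory 18 (2015).

\bibitem[BF92]{BF92} M. Bestvina and M. Feighn, \emph{A combination theorem for negatively curved groups}, J. Differential Geom. 35 (1992); addendum, 43 (1996).

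\bibitem[BK90]{BK90} H. Bass and R. Kulkarni, \emph{Uniform tree lattices}, J. Amer. Math. Soc. 3 (1990).

\bibitem[BK15]{BK15} M. Bourdon and B. Kleiner, \emph{Some applications of $\ell_p$-cohomology to boundaries of Gromov hyperbolic spaces}, Groups Geom. Dyn. 9 (2015).

\bibitem[BM91]{BM91} M. Bestvina and G. Mess, \emph{The boundary of negatively curved groups}, J. Amer. Math. Soc. 4 (1991).

\bibitem[BM00]{BM00} M. Burger and S. Mozes, \emph{Lattices in product of trees}, Publ. Math. IH\'ES 92 (2000).

\bibitem[Bou97]{Bou97} M. Bourdon, \emph{Immeubles hyperboliques, dimension conforme et rigidit\'e de Mostow}, Geom. Funct. Anal. 7 (1997).

\bibitem[Bow98]{Bow98} B. Bowditch, \emph{Cut points and canonical splittings of hyperbolic groups}, Acta Math. 180 (1998).

\bibitem[BP99]{BP99} M. Bourdon and H. Pajot, \emph{Poincar\'e inequalities and quasiconformal structure on the boundary of some hyperbolic buildings}, Proc. Amer. Math. Soc. 127 (1999).

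\bibitem[BP03]{BP03} M. Bourdon and H. Pajot, \emph{Cohomologie $\ell_p$ et espaces de Besov}, J. Reine Angew. Math. 558 (2003).

\bibitem[BS22]{BS22} M. Bridson and S. Shepherd, \emph{Leighton's theorem: extensions, limitations and quasitrees}, Algebr. Geom. Topol. 22 (2022).

\bibitem[CCMT15]{CCMT15} P.-E. Caprace, Y. Cornulier, N. Monod and R. Tessera, \emph{Amenable hyperbolic groups}, J. Eur. Math. Soc. 17 (2015).

\bibitem[CM11]{CM11} C. Cashen and N. Macura, \emph{Line patterns in free groups}, Geom. Topol. 15 (2011).

\bibitem[CM22]{CM22} M. Carrasco and J. Mackay, \emph{Conformal dimension of hyperbolic groups that split over elementary subgroups}, Invent. Math. 227 (2022).

\bibitem[Dun85]{Dun85} M. Dunwoody, \emph{The accessibility of finitely presented groups}, Invent. Math. 81 (1985).

\bibitem[GL17]{GL17} V. Guirardel and G. Levitt, \emph{JSJ decompositions of groups}, Ast\'erisque 395 (2017).

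\bibitem[Hag06]{Hag06} F. Haglund, \emph{Commensurability and separability of quasiconvex subgroups}, Algebr. Geom. Topol. 6 (2006).

\bibitem[Hua18]{Hua18} J. Huang, \emph{Commensurability of groups quasi-isometric to RAAGs}, Invent. Math. 213 (2018).

\bibitem[HW08]{HW08} F. Haglund and D. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008).

\bibitem[Kit87]{Kit87} B. Kitchens, \emph{Expansive dynamics on zero-dimensional groups}, Ergodic Theory Dynam. Systems 7 (1987).

\bibitem[KK00]{KK00} M. Kapovich and B. Kleiner, \emph{Hyperbolic groups with low-dimensional boundary}, Ann. Sci. \'Ec. Norm. Sup\'er. 33 (2000).

\bibitem[KM08]{KM08} B. Kr\"on and R. M\"oller, \emph{Analogues of Cayley graphs for topological groups}, Math. Z. 258 (2008).

\bibitem[Lei82]{Lei82} F. T. Leighton, \emph{Finite common coverings of graphs}, J. Combin. Theory Ser. B 33 (1982).

\bibitem[MSSW]{MSSW} A. Margolis, S. Shepherd, E. Stark and D. Woodhouse, \emph{Graphically discrete groups and rigidity}, arXiv:2303.04843.

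\bibitem[MSW03]{MSW03} L. Mosher, M. Sageev and K. Whyte, \emph{Quasi-actions on trees I. Bounded valence}, Ann. of Math. 158 (2003).

\bibitem[Rip82]{Rip82} E. Rips, \emph{Subgroups of small cancellation groups}, Bull. London Math. Soc. 14 (1982).

\bibitem[Sel01]{Sel01} Z. Sela, \emph{Diophantine geometry over groups I}, Publ. Math. IH\'ES 93 (2001).

\bibitem[She22]{She22} S. Shepherd, \emph{Two generalisations of Leighton's theorem}, with an appendix by G. Gardam and D. Woodhouse, Groups Geom. Dyn. 16 (2022).

\bibitem[She24]{She24} S. Shepherd, \emph{Commensurability of lattices in right-angled buildings}, Adv. Math. 441 (2024).

\bibitem[She26]{She26} S. Shepherd, \emph{Common overlattices in trees and trees with fins}, arXiv:2602.14646.

\bibitem[ShW22]{ShW22} S. Shepherd and D. Woodhouse, \emph{Quasi-isometric rigidity for graphs of virtually free groups with two-ended edge groups}, J. Reine Angew. Math. 782 (2022).

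\bibitem[SW19]{SW19} E. Stark and D. Woodhouse, \emph{Quasi-isometric groups with no common model geometry}, J. London Math. Soc. 99 (2019); arXiv:1711.05026.

\bibitem[SW24]{SW24} E. Stark and D. Woodhouse, \emph{Action rigidity for free products of hyperbolic manifold groups}, Ann. Inst. Fourier 74 (2024).

\bibitem[TT]{TT} A. Taam and N. Touikan, \emph{On the quasi-isometric rigidity of graphs of surface groups}, preprint (2019).

\bibitem[TW93]{TW93} C. Thomassen and W. Woess, \emph{Vertex-transitive graphs and accessibility}, J. Combin. Theory Ser. B 58 (1993).

\bibitem[Wis98]{Wis98} D. Wise, \emph{Incoherent negatively curved groups}, Proc. Amer. Math. Soc. 126 (1998).

\bibitem[Wis21]{Wis21} D. Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Studies 209, Princeton University Press, 2021.

\bibitem[Woo21]{Woo21} D. Woodhouse, \emph{Revisiting Leighton's theorem with the Haar measure}, Math. Proc. Cambridge Philos. Soc. 170 (2021).

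\end{thebibliography}

\end{document}
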